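\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{assertion}{Assertion}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\Res}{Res}
\title{Residues of Limit Elements and Finite Accumulation\\
for Acylindrically Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\footnotesize{\bf Abstract.}
Saito attached to a Cayley graph $(\Gamma,G)$ a space $\Omega(\Gamma,G)$ of limit elements and expressed certain sums of them by residues of growth functions. He assumed two conditions on the graph, the finiteness of $\Omega(\Gamma,G)$, and a meromorphic continuation of the growth function. We give a residue formula for each single limit element, and prove that it holds with none of these hypotheses for every acylindrically hyperbolic group and every finite generating system. For such a pair $\Omega(\Gamma,G)$ is finite, and the growth functions continue meromorphically across their circle of convergence $|t|=r$. In particular, the ball of radius $n$ has $(\lambda^{[n]}+O(\theta^n))r^{-n}$ elements, where $\lambda^{[n]}$ is positive and periodic and $\theta<1$.\par}

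\tableofcontents

\section{Introduction}

Let $\Gamma$ be a cancellative monoid with a finite generating system $G$, and let $\Gamma_n$ be the ball of radius $n$ in its Cayley graph. Guided by the Ising model, Saito \cite{Sa} studied the free energies $\M(\Gamma_n)/\#\Gamma_n$, which record the frequencies of all finite connected subgraphs in $\Gamma_n$. Their accumulation points form the space $\Omega(\Gamma,G)$ of {\it limit elements}. His main result \cite[\S11.5 Theorem 6]{Sa} relates this space to the poles of
\[
P(t)=\sum_{n\ge0}\#\Gamma_n\,t^n\qquad\text{and}\qquad P\M(t)=\sum_{n\ge0}\M(\Gamma_n)\,t^n
\]
on their circle of convergence $|t|=r$. It applies to a submonoid of a group under four hypotheses:
\begin{itemize}
\item[{\bf S}:] dead ends have density zero;
\item[{\bf I}:] $F\Gamma_1=gF\Gamma_1$ implies $F=gF$ for connected subgraphs $F$;
\item[i)] $\Omega(\Gamma,G)$ is finite;
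\item[ii)] $P(t)$ is meromorphic on a disc of radius greater than $r$.
\end{itemize}
The conclusion is a formula for the {\it traces}, the sums of limit elements along the fibers of a map $\pi_\Omega$ onto the space $\Omega(P)$ of opposite series. The formula contains a correction term which again involves the trace. Saito conjectured i) for hyperbolic groups and, with suitable generators, for mapping class groups and Artin groups \cite[\S1 and \S12 Conjecture 4]{Sa}.

We improve both the conclusion and the range of this theorem. Theorem 1 (\S2.2) expresses {\it each} limit element by residues, without using ii). It contains the trace formula and evaluates the correction term. Our main result, Theorem 3 (\S8.3), removes all four hypotheses for {\it every acylindrically hyperbolic group with every finite generating system}. For such a pair, $h=\#\Omega(\Gamma,G)$ is finite, both series are meromorphic on a disc of radius greater than $r$ with at most simple poles at the roots of $t^h=r^h$, and the free energies converge exponentially fast along each class $n\equiv e \bmod h$ to
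\[
\omega^{[e]}\ =\ \frac{\sum_{x^h=r^h}x^{-e-1}\Res_{t=x}P\M(t)}{\sum_{x^h=r^h}x^{-e-1}\Res_{t=x}P(t)} .
\]
The class includes non-elementary hyperbolic and relatively hyperbolic groups, mapping class groups of closed orientable surfaces of positive genus, and $\mathrm{Out}(F_n)$ for $n\ge2$ \cite{O}. Thus Saito's conjecture holds for hyperbolic groups and for these mapping class groups, with arbitrary generators. (Infinite elementary hyperbolic groups fall under \cite[\S11.1 Example 1]{Sa}.)

The closest earlier work is that of Calegari and Fujiwara \cite{CF}. For hyperbolic groups, the coefficients of $P\M(t)$ are rational functions \cite{Ca,EIZ}, and the growth is {\it purely exponential}, that is, $\#\Gamma_n\asymp r^{-n}$ \cite{Co}. Calegari and Fujiwara combined these facts with Perron--Frobenius theory to obtain periodic asymptotics for each subgraph count, and hence the finiteness of $\Omega(P)$. They recorded the finiteness of $\Omega(\Gamma,G)$ as open, and pointed out that {\bf S} fails for a triangle group. Their method rests on a finite automaton. None is available in our generality: a free product $H*\Z$ with the obvious generators has rational growth only if $H$ has.

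For general acylindrically hyperbolic groups, even the order of magnitude of $\#\Gamma_n$ was unknown. Yang \cite{Y} proved purely exponential growth when the Cayley graph has a strongly contracting element. Choi \cite[Question 1.7]{Ch} asked whether it holds for mapping class groups and $\mathrm{Out}(F_n)$, for some or for all generating sets. The best bounds we know are those of Ding and Yang \cite{DY1}; for mapping class groups they read $\#\Gamma_n=O(n^dr^{-n})$ for some $d$. The general question is listed as open in \cite{DY2}. We answer it in Theorem 2 (\S4.1), and Theorem 3 sharpens the answer to an asymptotic formula with exponentially small relative error.

The argument is arranged as follows. In \S2 we work with an arbitrary cancellative monoid and derive the residue formula from periodicity. This part is an elementary refinement of Saito's computation. The remaining sections establish periodicity for acylindrically hyperbolic groups.

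After two counting consequences of acylindricity (\S3), we prove purely exponential growth in \S4. We deduce that words which move slowly in the hyperbolic space are exponentially rare. In \S5 we show that a position of a word which is covered by no slow interval acts as a bottleneck for the competing geodesics.

Across such a position, a finite amount of information suffices to compute word lengths. This gives finite matrices, indexed by words, which are multiplicative apart from rare exceptions. In \S6 we sum the exceptions into an exact renewal equation and obtain the meromorphic continuation. A positivity argument in \S7 places the poles at roots of $t^h=r^h$. In \S8 we return to subgraph counts and prove Theorem 3. The cases which our method does not reach are described in \S9.

\section{Residues of limit elements}

In this section $\Gamma$ is any infinite cancellative monoid. We recall the limit space and compute its points when the free energies converge periodically.

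\subsection{The limit space}

Let $G\not\ni1$ be a finite set generating $\Gamma$ as a monoid, and let $\ell(g)$ be the least length of a word in $G$ representing $g$. Put
\[
\Gamma_n=\{\ell\le n\},\qquad \dot\Gamma_n=\{\ell=n\},\qquad \gamma_n=\#\Gamma_n,\qquad \dot\gamma_n=\#\dot\Gamma_n .
\]
The series $P(t)=\sum\gamma_nt^n$ and $\sum\dot\gamma_nt^n$ have the same radius of convergence $r\in(0,1]$. Both sequences are submultiplicative, so Fekete's lemma gives
\[
\gamma_n\ \ge\ \dot\gamma_n\ \ge\ r^{-n}. \tag{2.1.1}
\]

The Cayley graph has an edge of color $a$ from $g$ to $ga$ for each $a\in G$. Subgraphs are always full subgraphs. For an isomorphism class $S$ of non-empty finite connected colored graphs, let $A(S,\Gamma_n)$ be the number of subgraphs of $\Gamma_n$ in the class $S$. By \cite[(8.2.3) and \S10.1]{Sa},
\[
\M(\Gamma_n)\ =\ \sum_SA(S,\Gamma_n)\,\varphi(S)\ \in\ \prod_S\R\,\varphi(S), \tag{2.1.2}
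\]
where the right hand space has the product topology. The reader may take this as a definition, with the $\varphi(S)$ as formal symbols. The coefficient at the one-vertex graph is $\gamma_n$. All limits, residues and $O$-estimates in this space are meant coefficientwise, and implied constants may depend on $S$.

The space $\Omega(\Gamma,G)$ is the set of subsequential limits of $\M(\Gamma_n)/\gamma_n$. The space $\Omega(P)$ is the set of coefficientwise subsequential limits of $\sum_{j\le n}(\gamma_{n-j}/\gamma_n)s^j$.

\subsection{The residue formula for a periodic pair}

\begin{definition}
The pair $(\Gamma,G)$ is {\it periodic with period $h$} if, for each $e\in\Z/h\Z$, the limits
\[
\omega^{[e]}=\lim\frac{\M(\Gamma_n)}{\gamma_n},\qquad a_1^{[e]}=\lim\frac{\gamma_{n-1}}{\gamma_n}
\]
exist as $n\to\infty$ with $n\equiv e \bmod h$.
\end{definition}

Note that $a_1^{[e]}\ge1/\gamma_1$. As in \cite[\S11.3]{Sa}, put $a_j^{[e]}=a_1^{[e]}a_1^{[e-1]}\cdots a_1^{[e-j+1]}$ and $A_h^{[e]}(s)=\sum_{j=0}^{h-1}a_j^{[e]}s^j$. Write $Z_h=\{x\in\C\mid x^h=r^h\}$.

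\begin{theorem}
Let $(\Gamma,G)$ be periodic with period $h$.

{\bf 1.} For each $x\in Z_h$ the radial residue $\mathcal R(x)=\lim_{\tau\uparrow1}P\M(\tau x)/P(\tau r)$ exists, and for each $e$,
\[
h\,\omega^{[e]}\ =\ \sum_{x\in Z_h}A_h^{[e]}(r^{-1})\,(r/x)^e\,\mathcal R(x). \tag{2.2.1}
\]

{\bf 2.} If $A_h^{[e]}(x^{-1})\ne0$, the term of index $x$ in {\rm(2.2.1)} equals
\[
A_h^{[e]}(x^{-1})\,\lim_{\tau\uparrow1}\frac{P\M(\tau x)}{P(\tau x)} .
\]
\end{theorem}

\begin{proof}
1. Let $P_e$ and $P\M_e$ be the parts of the two series with exponents $n\equiv e$. By (2.1.1), $P_e(t)\to\infty$ as $t\uparrow r$. Hence an average of a convergent sequence with the weights $\gamma_nt^n/P_e(t)$, $n\equiv e$, tends to the limit of that sequence. This gives
\[
P\M_e(t)/P_e(t)\to\omega^{[e]},\qquad tP_{e-1}(t)/P_e(t)\to a_1^{[e]}\qquad(t\uparrow r).
\]
Therefore $P_e(t)/P(t)$ tends to $p_e=1/A_h^{[e]}(r^{-1})$, and $p_{e-j}=p_ea_j^{[e]}r^{-j}$. Since $P\M(\tau x)=\sum_e(x/r)^eP\M_e(\tau r)$, we obtain
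\[
\mathcal R(x)=\sum_{e\in\Z/h\Z}(x/r)^ep_e\,\omega^{[e]}. \tag{2.2.2}
\]
Fourier inversion on $\Z/h\Z$ yields (2.2.1).

2. The coefficient of (2.2.2) at the one-vertex graph is
\[
\lim_{\tau\uparrow1}\frac{P(\tau x)}{P(\tau r)}=\sum_{j=0}^{h-1}(x/r)^{e-j}p_{e-j}=(x/r)^ep_e\,A_h^{[e]}(x^{-1}).
\]
Divide $\mathcal R(x)$ by this non-zero number.
\end{proof}

\subsection{Comparison with the trace formula}

Suppose that $\Gamma$ embeds in a group and satisfies {\bf S}, {\bf I} and i). By \cite[\S11.2 Theorem 1 and \S11.5 Lemma]{Sa}, the pair is periodic with period $h=\#\Omega(\Gamma,G)$. The numbers $a_1^{[e]}$ have minimal period $h_0=\#\Omega(P)$, a divisor of $h$, and $\mathrm{Trace}^{[e]}$ is the sum of the $\omega^{[e']}$ with $e'\equiv e\bmod h_0$.

The identity $p_{e-h}=p_e$ gives $a^{[e]}_{h_0}=r^{h_0}$, so $A_h^{[e]}(x^{-1})=(h/h_0)A_{h_0}^{[e]}(x^{-1})$ for $x\in Z_{h_0}$. Let $Z'$ be the subset of $Z_{h_0}$ where this value is non-zero. When (2.2.1) is summed over $e'\equiv e\bmod h_0$, the terms with $x\notin Z_{h_0}$ cancel, and we find
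\[
h_0\,\mathrm{Trace}^{[e]}-\sum_{x\in Z_{h_0}\setminus Z'}A_h^{[e]}(r^{-1})(r/x)^e\,\mathcal R(x)
=\frac h{h_0}\sum_{x\in Z'}A_{h_0}^{[e]}(x^{-1})\lim_{\tau\uparrow1}\frac{P\M(\tau x)}{P(\tau x)} .
\]
If ii) also holds, $Z'$ is the set of poles of $P$ of highest order on $|t|=r$, by \cite[(11.3.6), (11.4.3)]{Sa}. The identity above is then the trace formula \cite[(11.5.6)]{Sa}, with its correction term written as a sum of residues.

\section{Acylindrical actions}

We fix the setting for \S\S3--8 and extract the two consequences of acylindricity that are needed later.

\subsection{Setting}

From now on $\Gamma$ is a group and $G\not\ni1$ is a finite set generating it as a monoid. We do not require $G=G^{-1}$. Put
\[
\kappa=\max_{a\in G}\ell(a^{-1}),\qquad \|g\|=\max\{\ell(g),\ell(g^{-1})\},\qquad B_\rho=\{g\mid\|g\|\le\rho\}.
\]
The function $\|\cdot\|$ is symmetric and subadditive, $\|g\|\le\kappa\ell(g)$, and $|\ell(gz)-\ell(g)|\le\|z\|$. A {\it path} of length $n$ is a sequence $v_0,\dots,v_n$ in $\Gamma$ with $v_{j-1}^{-1}v_j\in G$. It is a {\it geodesic} if $n=\ell(v_0^{-1}v_n)$.

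We assume that $\Gamma$ is {\it acylindrically hyperbolic}. This means that $\Gamma$ is not virtually cyclic and acts isometrically, with unbounded orbits, on a geodesic space $(X,d)$ such that the following two conditions hold.

(H) There is $\delta\ge0$ such that the products $(x|y)_p=\frac12(d(p,x)+d(p,y)-d(x,y))$ satisfy $(x|z)_p\ge\min\{(x|y)_p,(y|z)_p\}-\delta$.

(A) For every $\varepsilon$ there are $D,N$ such that, whenever $d(p,q)\ge D$, at most $N$ elements of $\Gamma$ move both $p$ and $q$ by at most $\varepsilon$.

Fix $o\in X$ and write $|g|_X=d(o,go)$. After rescaling $d$ we have $|g|_X\le\ell(g)$. By \cite[Theorem 1.1]{O}, $\Gamma$ contains loxodromic elements $f_1,f_2,f_3$ with pairwise disjoint pairs of limit points. Hence
\[
\beta_0=\sup\{(f_i^ko\,|\,f_j^lo)_o\mid i\ne j,\ k,l\in\Z\}<\infty. \tag{3.1.1}
\]
High powers of $f_1$ and $f_2$ generate a free group of rank two, so $r<1$.

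\subsection{Points between two points}

We say that $p$ is {\it $\beta$-between} $x$ and $y$ if $(x|y)_p\le\beta$. The identity $(y|z)_x+(x|z)_y=d(x,y)$ will be used without comment.

\begin{assertion}
{\rm i)} If $p$ and $q$ are $\beta$-between $x$ and $y$, then
\[
d(p,q)\le|d(x,p)-d(x,q)|+2\beta+2\delta .
\]

{\rm ii)} If $p$ lies on a geodesic $[x,y]$ and $(z|y)_x+2\delta<d(x,p)\le(z'|y)_x$, then $p$ is $2\delta$-between $z$ and $z'$.
\end{assertion}

\begin{proof}
i) In terms of distances, (H) says
\[
d(p,q)+d(x,y)\le\max\{d(x,p)+d(q,y),\ d(x,q)+d(p,y)\}+2\delta .
\]
Insert $d(q,y)\le d(x,y)-d(x,q)+2\beta$ and the same bound for $p$.

ii) Since $(p|y)_x=d(x,p)$, condition (H) gives $(p|z')_x\ge d(x,p)-\delta$, that is, $(x|z')_p\le\delta$. The triangle inequality gives $(p|z)_x\le(y|z)_x$, so $(x|z)_p>2\delta$. Now $\delta\ge(x|z')_p\ge\min\{(x|z)_p,(z|z')_p\}-\delta$ forces $(z|z')_p\le2\delta$.
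\end{proof}

\subsection{Counting translates along a segment}

\begin{lemma}
For every $\beta\ge0$ there are $D_\beta,N_\beta>0$ with the following properties.

{\rm i)} Let $p,q,x,y\in X$ with $d(p,q)\ge D_\beta$, and let $J\subset\R$ be an interval of length $L$. There are at most $N_\beta(L+1)$ elements $g$ such that $gp$ and $gq$ are $\beta$-between $x$ and $y$, and $d(x,gp)\in J$.

{\rm ii)} Let $a,b\in\Gamma$. Only finitely many $g$ admit points $p,q$ with $d(p,q)\ge D_\beta$, both of which are $\beta$-between $o$ and $ao$ and also $\beta$-between $go$ and $gbo$.
\end{lemma}

\begin{proof}
Apply (A) with $\varepsilon=2(1+2\beta+2\delta)$, and let $D_\beta=D$.

i) Attach to $g$ the integer parts of $d(x,gp)$ and $d(x,gq)$. The first takes at most $L+2$ values. By 3.2 Assertion i), $|d(x,gp)-d(x,gq)|$ lies in $[d(p,q)-2\beta-2\delta,\,d(p,q)]$. So, once the first is given, the second takes at most $2(2\beta+2\delta+3)$ values. If $g$ and $g'$ have the same data, the same Assertion shows that $g^{-1}g'$ moves $p$ and $q$ by at most $\varepsilon$. Thus each value of the data occurs at most $N$ times.

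ii) Choose $p,q$ for each such $g$, and attach to $g$ the integer parts of the four distances from $p,q$ to $o,go$. These distances are at most $\max\{|a|_X,|b|_X\}+2\beta$, so the data take finitely many values. Suppose $(g,p,q)$ and $(g',p',q')$ have the same data. By 3.2 Assertion i), both $d(p,p')$ and $d(g^{-1}p,g'^{-1}p')$ are at most $\varepsilon/2$. Hence $g'g^{-1}$ moves $p$ by at most $\varepsilon$, and likewise $q$. For fixed $g$ this leaves at most $N$ choices of $g'$.
\end{proof}

\section{Purely exponential growth}

We determine the order of magnitude of $\gamma_n$, and then use it to count the words which make little progress in $X$.

\subsection{The upper bound}

Joining two elements by one of three fixed loxodromic elements is a familiar device; see the extension lemma of \cite{Y}, and \cite{F} for acylindrical actions. The resulting map has fibers of linear size. We apply it to the whole growth series, where this loss still leaves a bound in the mean. That a mean bound implies a pointwise bound for a submultiplicative sequence was used by Hutchcroft \cite{H} for self-avoiding walks.

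\begin{theorem}
There is a constant $C_0\ge1$ such that, for all $L\ge0$ and $n\ge0$,
\[
\sum_{|g|_X\le L}r^{\ell(g)}\le C_0(L+1), \tag{4.1.1}
\]
\[
r^{-n}\le\dot\gamma_n\le\gamma_n\le C_0r^{-n}. \tag{4.1.2}
\]
\end{theorem}

\begin{proof}
Put $\beta=\beta_0+2\delta$. Replace the $f_i$ by powers so that $|f_i|_X>\max\{D_\beta,2\beta\}$; the products in (3.1.1) remain bounded by $\beta_0$. Let $l=\max_i\ell(f_i)$.

Let $g,k\in\Gamma$. By (H), at most one index $i$ has $(g^{-1}o|f_io)_o>\beta_0+\delta$, and at most one has $(f_i^{-1}o|ko)_o>\beta_0+\delta$. Choose a remaining index $i$, and set $\Psi(g,k)=gf_ik$. The points $p=go$, $q=gf_io$ and $y=\Psi(g,k)o$ satisfy
\[
(o|q)_p\le\beta_0+\delta,\qquad(p|y)_q\le\beta_0+\delta .
\]
Then $(y|q)_p=d(p,q)-(p|y)_q>\beta$. By (H), $\min\{(o|y)_p,(y|q)_p\}\le(o|q)_p+\delta\le\beta$, so $(o|y)_p\le\beta$. Symmetrically, $(o|y)_q\le\beta$.

Thus $go$ and $gf_io$ are $\beta$-between $o$ and $\Psi(g,k)o$. The element $k$ is determined by $g$, $i$ and $\Psi(g,k)$. By 3.3 Lemma i), the fibers of $\Psi$ on $\{g\mid|g|_X\le L\}\times\Gamma$ have at most $3N_\beta(L+1)$ elements. Since $\ell(\Psi(g,k))\le\ell(g)+l+\ell(k)$, we get for $0<t<r$
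\[
t^l\Big(\sum_{|g|_X\le L}t^{\ell(g)}\Big)\Big(\sum_{k\in\Gamma}t^{\ell(k)}\Big)\ \le\ 3N_\beta(L+1)\sum_{w\in\Gamma}t^{\ell(w)} .
\]
The sum over $\Gamma$ is finite and can be cancelled. Letting $t\uparrow r$ gives (4.1.1) with the constant $C=3N_\beta r^{-l}$.

Put $b_n=\dot\gamma_nr^n$. As $|g|_X\le\ell(g)$, we have $b_0+\dots+b_n\le C(n+1)$. Submultiplicativity gives
\[
\sqrt{b_n}\le\sqrt{b_jb_{n-j}}\le\tfrac12(b_j+b_{n-j})\qquad(0\le j\le n).
\]
Averaging over $j$ yields $b_n\le C^2$. Hence $\gamma_n\le C^2r^{-n}/(1-r)$. The lower bound is (2.1.1).
\end{proof}

\subsection{Progress in the hyperbolic space}

\begin{assertion}
Put $D=D_{2\delta}+2\delta+1$. For $y\in X$ and integers $n,j\ge0$, the proportion of elements $g\in\dot\Gamma_n$ with $(go|y)_o\ge j+D$ is at most $C_0N_{2\delta}(2j+1)r^j$.
\end{assertion}

\begin{proof}
We may assume that such a $g$ exists, so that $n\ge j$ and $d(o,y)\ge j+D$. Let $p,q\in[o,y]$ be at distances $j+2\delta+1$ and $j+D$ from $o$. Write each such $g$ as $uv$ with $u\in\dot\Gamma_j$ and $v\in\dot\Gamma_{n-j}$. Since $(uo|y)_o\le j$, 3.2 Assertion ii) shows that $p$ and $q$ are $2\delta$-between $uo$ and $go$.

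So $u^{-1}p$ and $u^{-1}q$ are $2\delta$-between $o$ and $vo$, and $d(o,u^{-1}p)$ is within $j$ of $d(o,p)$. By 3.3 Lemma i), each $v$ occurs with at most $N_{2\delta}(2j+1)$ elements $u$. Finally, $\dot\gamma_{n-j}/\dot\gamma_n\le C_0r^j$ by (4.1.2).
\end{proof}

\begin{lemma}
There are $\sigma,\eta>0$ and $C_1\ge C_0$ such that, for all $k\in\Gamma$ and $n\ge0$,
\[
r^n\sum_{g\in\dot\Gamma_n}\exp(-\sigma|kg|_X)\ \le\ C_1\exp(-2\eta n)\exp(-\sigma|k|_X). \tag{4.2.1}
\]
\end{lemma}

\begin{proof}
Let $\mathbb E_n$ denote the mean over $g\in\dot\Gamma_n$. Choose $\sigma>0$ with $r\exp(4\sigma)<1$. By the Assertion, $\mathbb E_n\exp(4\sigma(go|y)_o)\le C$ for a constant $C$ independent of $n$ and $y$. By (4.1.1) and (2.1.1), for each $L$ the proportion of $g\in\dot\Gamma_n$ with $|g|_X\le L$ tends to $0$. Hence $\mathbb E_n\exp(-2\sigma|g|_X)\to0$.

We have $|kg|_X=|k|_X+|g|_X-2(go|k^{-1}o)_o$. By the Cauchy--Schwarz inequality, the left side of (4.2.1) is at most
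\[
C_0\big(C\,\mathbb E_n\exp(-2\sigma|g|_X)\big)^{1/2}\exp(-\sigma|k|_X).
\]
For some $n=n_*\ge1$ this is at most $\frac12\exp(-\sigma|k|_X)$, for all $k$.

For general $n$, cut a shortest word for $g$ into $\lfloor n/n_*\rfloor$ pieces of length $n_*$ and one shorter piece, and sum over the pieces from right to left. Each full piece contributes a factor $\frac12$, and the short one at most $C_0\exp(\sigma n_*)$. This gives (4.2.1) with $2\eta=(\log2)/n_*$.
\end{proof}

\begin{remark}
For $G=G^{-1}$, the exponential rarity of elements with small $|g|_X/\ell(g)$ is a theorem of Ding and Yang \cite{DY2}, proved with projection complexes. We need the uniformity in $k$, because we shall also count words which are not geodesic.
\end{remark}

\subsection{Normal words and slow intervals}

For a word $w=a_1\cdots a_n$ in $G$, write $|w|=n$ and $w_j=a_1\cdots a_j$. The same symbols denote the corresponding elements of $\Gamma$. Fix a linear order on $G$. The word $w$ is {\it normal} if, for $1\le j\le n$,
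\[
\ell(w_j)=j\qquad\text{and}\qquad\ell(w_jb^{-1})\ge j\ \text{ for all }b\in G\text{ with }b<a_j. \tag{4.3.1}
\]
Every $g\in\Gamma$ has exactly one normal word. Indeed, if $g\ne1$, its last letter must be the least $a$ with $\ell(ga^{-1})=\ell(g)-1$, and we conclude by induction. We call $ga^{-1}$ the {\it parent} of $g$. Subwords of normal words are normal, since a violation of (4.3.1) persists when a word is extended on either side.

Put $c=\min\{1,\eta/\sigma\}$. An interval $[i,j]$ with integer ends $0\le i<j\le n$ is {\it slow} for $w$ if $|w_i^{-1}w_j|_X<c(j-i)$.

\begin{cor}
Divide $[0,n]$ at integer points into $q$ pieces. Let $\mathcal J$ be a family of disjoint intervals, each a union of pieces, of total length $L$. The number of words of length $n$ which are normal on each piece, and for which every member of $\mathcal J$ is slow, is at most $C_1^{\,q}\exp(-\eta L)\,r^{-n}$.
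\end{cor}

\begin{proof}
Let $[i,j]\in\mathcal J$ consist of $q'$ pieces. The indicator of its slowness is at most $\exp(\eta(j-i)-\sigma|w_i^{-1}w_j|_X)$. Applying (4.2.1) to each piece, we find at most $C_1^{\,q'}\exp(-\eta(j-i))r^{-(j-i)}$ ways to fill $[i,j]$. For the pieces outside $\mathcal J$ use (4.1.2).
\end{proof}

\section{Free positions}

We show that the competitors of a word must pass near every position which no slow interval covers. As a result, word lengths split at such a position.

\subsection{Contact of two paths}

The next statement is a form of the geometric separation phenomenon of Sisto \cite{Si}. Related recurrence statements are used in \cite{Ch,DY2}.

\begin{assertion}
There is an integer $\rho_0\ge1$ with the following property. Let $u_0,\dots,u_n$ and $v_0,\dots,v_{n'}$ be paths with $n\ge\rho_0$, $n'\le2n$ and
\[
d(u_0o,u_no)\ge cn,\qquad d(u_0o,v_0o)\le cn/4,\qquad d(u_no,v_{n'}o)\le cn/4 .
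\]
Then $v_j\in u_iB_{\rho_0}$ for some $j$ and some $i$ with $0<i<n$.
\end{assertion}

\begin{proof}
Put $x=u_0o$, $y=u_no$, $L=d(x,y)$ and $\pi(g)=(go|y)_x$. The function $\pi$ changes by at most $1$ at each step of a path, and
\[
\pi(u_0)=0,\quad\pi(u_n)=L,\quad\pi(v_0)\le L/4,\quad\pi(v_{n'})\ge3L/4 .
\]
Let $D=D_{2\delta}+2\delta+2$ and require $c\rho_0\ge2D$. Then $J=\lfloor L/(2D)\rfloor\ge cn/(4D)$. For $0\le k\le J$ put $l_k=L/4+kD$. Let $i_k$ and $j_k$ be the first indices at which $\pi\ge l_k$ on the two paths. At these indices $\pi\le l_k+1$. For some $k<J$,
\[
(i_{k+1}-i_k)+(j_{k+1}-j_k)\le3n/J\le12D/c .
\]
Thus $a=u_{i_k}^{-1}u_{i_{k+1}}$ and $b=v_{j_k}^{-1}v_{j_{k+1}}$ belong to a fixed finite set.

Take $p,q\in[x,y]$ at distances $l_k+2\delta+2$ and $l_{k+1}$ from $x$, so that $d(p,q)=D_{2\delta}$. By 3.2 Assertion ii), both are $2\delta$-between $u_{i_k}o$ and $u_{i_{k+1}}o$, and also between $v_{j_k}o$ and $v_{j_{k+1}}o$. Translate by $u_{i_k}^{-1}$ and apply 3.3 Lemma ii). We find that $u_{i_k}^{-1}v_{j_k}$ lies in a finite set independent of the paths. Choose $\rho_0$ so that $B_{\rho_0}$ contains this set. Finally, $0<i_k<n$ because $0<\pi(u_{i_k})<L$.
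\end{proof}

\subsection{Splitting of word lengths}

For an integer parameter $m\ge4(\rho_0+\kappa)/c$, put
\[
\rho=2\kappa m,\qquad M=\lceil8\kappa/c\rceil\,m . \tag{5.2.1}
\]
Then $\rho\le cM/4$ and $M\ge8m$.

\begin{definition}
A position $k$ of a word $w$, with $0<k<|w|$, is {\it free} if no slow interval of $w$ contains $[k-m,k+m]$.
\end{definition}

A free position stays free in every subword that has it in its interior.

\begin{lemma}
Let $w=uv$ be a word with $|u|\ge M$ and $|v|\ge1$, in which the position $|u|$ is free. Let $y\in B_\rho$ and $\|z\|\le\max\{\kappa,c|v|/4\}$. Then every geodesic from $y$ to $wz$ meets $uB_\rho$. In particular,
\[
\ell(y^{-1}uvz)=\min_{x\in B_\rho}\big(\ell(y^{-1}ux)+\ell(x^{-1}vz)\big). \tag{5.2.2}
\]
\end{lemma}

\begin{proof}
If $|v|<m$, then $\|vz\|\le2\kappa m$, so the endpoint $wz$ lies in $uB_\rho$. Let $|v|\ge m$, so that $\|z\|\le c|v|/4$. Put $k=|u|$. Consider the subpaths of the geodesic which run from a vertex $w_iy'$ to a vertex $w_jz'$ with
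\[
i\le k-m,\qquad j\ge k+m,\qquad\|y'\|\le c(k-i)/4,\qquad\|z'\|\le c(j-k)/4 .
\]
The whole geodesic is one of them. Choose one with $j-i$ minimal.

Its length is at most $\|y'\|+(j-i)+\|z'\|\le2(j-i)$. Also $j-i\ge\rho_0$, and $[i,j]$ is not slow. By 5.1 Assertion, the subpath contains a vertex $w_{i'}x$ with $i<i'<j$ and $\|x\|\le\rho_0\le cm/4$. If $|i'-k|\ge m$, this vertex could replace one end of the subpath, contrary to minimality. Hence $|i'-k|<m$, and $\|u^{-1}w_{i'}x\|\le\kappa m+\rho_0\le\rho$.

This proves the first claim and the inequality $\ge$ in (5.2.2). The opposite inequality is subadditivity.
\end{proof}

\section{The renewal equation}

We encode normal words by finite matrices which multiply across free positions. Their failure to multiply elsewhere is then absorbed into a power series with a larger radius of convergence.

\subsection{Local functions}

The {\it profile} of $g\in\Gamma$ is the function $\xi_g(z)=\ell(gz)-\ell(g)$ on $\Gamma$. A function $f:\Gamma\to\R$ is {\it local} if $f(g)=\phi(\xi_g|_F)$ for a finite set $F\subset\Gamma$ and a bounded function $\phi$ on $\Z^F$. The local functions form a vector space closed under $f\mapsto|f|$. Put
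\[
\mu_n(f)=r^n\sum_{g\in\dot\Gamma_n}f(g),\qquad(Qf)(g)=r\sum_{g'\text{ with parent }g}f(g'),
\]
so that $\mu_{n+1}(f)=\mu_n(Qf)$.

The operator $Q$ preserves local functions. Indeed, $ga$ has parent $g$ exactly when $\xi_g(a)=1$ and $\xi_g(ab^{-1})\ge1$ for all $b<a$, and then $\xi_{ga}(z)=\xi_g(az)-1$.

In the other direction, the last letter of the normal word of $g$ is the least $a$ with $\xi_g(a^{-1})=-1$, and there is no such $a$ exactly when $g=1$. The parent has the profile $z\mapsto\xi_g(a^{-1}z)+1$. So any function of the last $i$ letters and of finitely many values of the profile of the $i$th ancestor, extended by zero to $\{\ell<i\}$, is local.

\subsection{Transition matrices}

The states below are modelled on Cannon's method \cite{Ca} and on the tournaments of \cite{CF}. Let $\Xi$ be the finite set of functions $\xi:B_\rho\to\Z\cap[-\rho,\rho]$ with $\xi(1)=0$. For $\xi\in\Xi$ and a word $w$, define a function $\xi\cdot w$ on $\Gamma$ by
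\[
(\xi\cdot w)(z)=\min_{y\in B_\rho}\big(\xi(y)+\ell(y^{-1}wz)\big)-|w|. \tag{6.2.1}
\]
We say that $\xi$ {\it accepts} $w=a_1\cdots a_n$ if, for $1\le j\le n$,
\[
(\xi\cdot w_j)(1)=0\qquad\text{and}\qquad(\xi\cdot w_j)(b^{-1})\ge0\ \text{ for all }b<a_j .
\]
If $\xi$ accepts a non-empty word $w$, then $|(\xi\cdot w)(z)|\le\|z\|$, so $(\xi\cdot w)|_{B_\rho}\in\Xi$. Taking $y=1$ in (6.2.1) gives $(\xi\cdot w)(z)\le\ell(wz)-|w|$. Hence {\it accepted words are normal}. For the initial state $\xi=\ell|_{B_\rho}$ this inequality is an equality. So the initial state accepts every normal word $w$ and sends it to its profile $\xi_w$.

Let $W$ be the set of normal words of length $M$, called {\it blocks}. Let $W^k$ be the set of concatenations of $k$ blocks. These {\it block words} need not be normal.

For a non-empty block word $w$, let $T(w)$ be the $\Xi\times\Xi$ matrix whose $(\xi,\xi')$ entry is $1$ if $\xi$ accepts $w$ and $\xi'=(\xi\cdot w)|_{B_\rho}$, and $0$ otherwise. Put $T(\emptyset)=I$. Fix a local function $f(g)=\phi(\xi_g|_F)$. For any block word $w$, let $U(w)$ be the column vector whose $\xi$ entry is $\phi((\xi\cdot w)|_F)$ if $\xi$ accepts $w$, and $0$ otherwise.

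Let $\alpha$ be the unit row vector at the initial state. If $w$ is normal, then $\alpha T(w)$ is the unit vector at $\xi_w|_{B_\rho}$, and $\alpha U(w)=f(w)$. If $w$ is not normal, then $T(w)=0$ and $U(w)=0$. We write $|\cdot|_\infty$ for the maximal absolute row sum. Then $|T(w)|_\infty\le1$ and $|U(w)|_\infty\le\sup|\phi|$.

\begin{assertion}
Let $u,v$ be non-empty block words such that the position $|u|$ is free in $uv$. Then $T(uv)=T(u)T(v)$. If moreover $F\subset B_{c|v|/4}$, then $U(uv)=T(u)U(v)$.
\end{assertion}

\begin{proof}
If $\xi$ does not accept $u$, the $\xi$ rows of all these matrices vanish. Otherwise put $\xi'=(\xi\cdot u)|_{B_\rho}$. Substituting (5.2.2) into (6.2.1), we get $(\xi\cdot uv')(z)=(\xi'\cdot v')(z)$ for every non-empty prefix $v'$ of $v$ and all $z$ with $\|z\|\le\max\{\kappa,c|v'|/4\}$. The cases $z=1$ and $z=b^{-1}$ show that $\xi$ accepts $uv$ if and only if $\xi'$ accepts $v$. The case $v'=v$ then gives both formulas, since $\rho\le cM/4\le c|v|/4$.
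\end{proof}

\subsection{Irreducible parts}

Treat the blocks as non-commuting variables, and form the series $\mathbf T=\sum T(w)w$ and $\mathbf U=\sum U(w)w$ over all block words. Define $\mathbf K=I-\mathbf T^{-1}$ and $\mathbf V=\mathbf T^{-1}\mathbf U$. Their coefficients are
\begin{align*}
K(w)&=\sum_{j\ge1}\ \sum_{w=u^1\cdots u^j}(-1)^{j-1}T(u^1)\cdots T(u^j),\\
V(w)&=\sum_{j\ge0}\ \sum_{w=u^1\cdots u^jv}(-1)^{j}T(u^1)\cdots T(u^j)U(v),
\end{align*}
where the $u^i$ are non-empty block words and $v$ is a possibly empty one. By construction,
\[
\mathbf T=\sum_{j\ge0}\mathbf K^j,\qquad\mathbf U=\sum_{j\ge0}\mathbf K^j\mathbf V. \tag{6.3.1}
\]
This inversion is the one underlying renewal theory and the lace expansion \cite{MS}. In symbolic dynamics, Buzzi \cite{Bu} derived meromorphic continuations from the rarity of long constraints; slow intervals play a similar part here.

\begin{lemma}
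The parameter $m$ can be chosen, independently of $f$, so that
\[
r^{kM}\sum_{w\in W^k}|K(w)|_\infty=O(4^{-k}),\qquad r^{kM}\sum_{w\in W^k}|V(w)|_\infty=O(4^{-k}). \tag{6.3.2}
\]
\end{lemma}

\begin{proof}
a) {\it Cancellation.} Let $w\in W^k$ and suppose that the position $iM$ is free, where $1\le i\le k-1$. Pair the factorizations of $w$ by adding or removing a cut at $iM$. By 6.2 Assertion, paired terms of $K(w)$ cancel, so $K(w)=0$. Choose an integer $k_F\ge1$ with $F\subset B_{ck_FM/4}$. If $i\le k-k_F$, the same pairing gives $V(w)=0$. For every $w\in W^k$, counting terms gives $|K(w)|_\infty\le2^k$ and $|V(w)|_\infty\le2^k\sup|\phi|$.

b) {\it Counting.} Let $1\le k'<k$, and let $w\in W^k$ be a word in which none of $M,2M,\dots,k'M$ is free. Choose a slow interval containing $[iM-m,iM+m]$ for each $i\le k'$. Their union has length at least $2mk'$. Take a minimal subfamily with the same union and number it from left to right. The odd-numbered members are pairwise disjoint, and so are the even-numbered ones. Hence $w$ has a family $\mathcal J$ of at most $k$ disjoint slow intervals of total length at least $mk'$.

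Such a family is determined by its set of endpoints, so the number of possible families is at most $\sum_{i\le2k}\binom{kM+1}i\le(3M)^{2k}$. These endpoints and the multiples of $M$ divide $[0,kM]$ into at most $3k$ pieces. Each piece lies in a block, so $w$ is normal on it. By 4.3 Corollary, the number of words $w$ under consideration is at most
\[
(3M)^{2k}C_1^{3k}\exp(-\eta mk')\,r^{-kM}.
\]

c) Since $M$ is linear in $m$, we can choose $m$ with $2(3M)^2C_1^3\exp(-\eta m)\le1/4$. Combine a) and b), with $k'=k-1$ for $K$ and $k'=k-k_F$ for $V$.
\end{proof}

We keep this value of $m$ until the end of \S8.1.

\subsection{Meromorphic continuation}

Put $U_k=r^{kM}\sum_{w\in W^k}U(w)$ and $\widehat U(\tau)=\sum_kU_k\tau^k$. Define $\widehat K(\tau)$ and $\widehat V(\tau)$ in the same way. Note that $\alpha U_k=\mu_{kM}(f)$.

\begin{cor}
There are a finite subset $\Theta$ of the unit circle and a number $\tau_0>1$, both independent of $f$, such that
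\[
U_k=\sum_{\zeta\in\Theta}\zeta^k\mathbf u_\zeta+O(\tau_0^{-k}) \tag{6.4.1}
\]
for some vectors $\mathbf u_\zeta\in\C^\Xi$ depending on $f$.
\end{cor}

\begin{proof}
By (6.3.2), $\widehat K$ and $\widehat V$ are holomorphic for $|\tau|<4$, and $\widehat K(0)=0$. By (6.3.1), $\widehat U=(I-\widehat K)^{-1}\widehat V$. So $\widehat U$ is meromorphic for $|\tau|<4$, with poles only at zeros of $\det(I-\widehat K(\tau))$. This determinant does not depend on $f$. Let $\Theta$ consist of the inverses of its zeros on the unit circle. Choose $\tau_0\in(1,4)$ so that it has no zero with $1<|\tau|\le\tau_0$.

Only normal words contribute to $U_k$, so the $U_k$ are bounded by (4.1.2). Thus $|\widehat U(\tau)|_\infty=O(1/(1-|\tau|))$ in the open unit disc. There are therefore no poles in this disc, and those on its boundary are simple. Subtract their principal parts and apply Cauchy's estimate on $|\tau|=\tau_0$.
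\end{proof}

\section{Periodicity}

We must still show that only roots of unity contribute to $\mu_{kM}(f)$. The coefficients of $\widehat K$ have no fixed sign, so we return to the positive operator $Q$.

\subsection{Positive operators with a finite dimensional attractor}

The following is a standard argument of Perron--Frobenius type. It uses Yudin's theorem that a finite dimensional Archimedean vector lattice is order isomorphic to some $\R^d$ with the coordinatewise order \cite[Chap.~II, \S3]{Sc}.

\begin{lemma}
Let $\mathcal Q$ be a positive linear contraction of a real Banach lattice $\mathcal E$. Let $Y\subset\mathcal E$ be a finite dimensional subspace and $\Theta$ a finite subset of the unit circle. Suppose that for each $f$ in a dense subspace there are $f_\zeta\in Y\otimes\C$ with
\[
\mathcal Q^kf-\operatorname{Re}\sum_{\zeta\in\Theta}\zeta^kf_\zeta\to0\qquad(k\to\infty).
\]
Then there is an integer $p\ge1$ such that $\mathcal Q^{k+p}f-\mathcal Q^kf\to0$ for all these $f$.
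\end{lemma}

\begin{proof}
Choose $k_i\to\infty$ with $\zeta^{k_i}\to1$ for all $\zeta\in\Theta$. For $j\in\Z$, the strong limit $\Pi_j=\lim_i\mathcal Q^{k_i+j}$ exists on the dense subspace, and hence on $\mathcal E$. It is a positive contraction with values in $Y$. On the dense subspace, $\Pi_jf=\operatorname{Re}\sum\zeta^jf_\zeta$, so $\mathcal Q^kf-\Pi_kf\to0$. We have $\mathcal Q^k\Pi_j=\Pi_{k+j}$. Taking $k=k_i+l$ and passing to the limit gives $\Pi_l\Pi_j=\Pi_{l+j}$.

Thus $\Pi_0$ is a positive projection. Its range $Y_0$ is a vector lattice for the induced order, the supremum of $f$ and $f'$ being $\Pi_0(f\vee f')$. It is Archimedean because $\mathcal E$ is, so $Y_0\simeq\R^d$. On $Y_0$ the map $\Pi_1$ and its inverse $\Pi_{-1}$ are positive. Hence $\Pi_1$ permutes the coordinate rays, and $\Pi_p$ is diagonal with positive entries for $p=d!$. As $\Pi_p$ and $\Pi_{-p}$ are both contractions, these entries equal $1$. So $\Pi_{k+p}=\Pi_k$ for all $k$.
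\end{proof}

\subsection{Averages of local functions}

\begin{assertion}
There are an integer $h'\ge1$ and a number $\theta\in(r,1)$ such that every local function $f$ satisfies
\[
\mu_n(f)=\mu^{[n]}(f)+O(\theta^n), \tag{7.2.1}
\]
where $\mu^{[n]}(f)$ depends only on $f$ and on $n\bmod h'$.
\end{assertion}

\begin{proof}
a) Consider the seminorm $\|f\|_*=\limsup_{n\to\infty}\mu_{nM}(|f|)$. Let $\mathcal E$ be the completion of the space of local functions modulo those of seminorm zero. It is a Banach lattice, and any $\|\cdot\|_*$-limit of local functions defines an element of it. Since $|Q^Mf|\le Q^M|f|$, the operator $\mathcal Q=Q^M$ extends to a positive contraction of $\mathcal E$.

b) We verify the hypothesis of 7.1 Lemma. Let $u$ be a normal block word and $k\ge1$. Then $(\mathcal Q^kf)(u)=r^{kM}\sum_{v\in W^k}\alpha U(uv)$. Expand $U(uv)$ by (6.3.1), and sort the terms by the factor which contains the first block of $v$. This gives
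\[
U(uv)=\sum_{u=u'u''}T(u')\Big(V(u''v)+\sum_{v=v'v'',\ v'\ne\emptyset}K(u''v')\,U(v'')\Big),
\]
where all factors are block words. Consequently, on elements of length divisible by $M$,
\[
\mathcal Q^kf=R_k+\sum_{j=1}^kH_j\,U_{k-j}, \tag{7.2.2}
\]
where
\begin{align*}
H_j(u)&=r^{jM}\sum_{u=u'u''}\ \sum_{v\in W^j}\alpha T(u')K(u''v),\\
R_k(u)&=r^{kM}\sum_{u=u'u''}\ \sum_{v\in W^k}\alpha T(u')V(u''v).
\end{align*}

Let $H_{i,j}$ be the term of $H_j$ with $u''\in W^i$, taken to be zero if $|u|<iM$. It depends only on $u''$ and $\xi_{u'}|_{B_\rho}$, so its entries are local by 6.1. Summing separately over the normal words $u'$ and over $u''v$, we get, uniformly in $n$,
\[
\mu_{nM}(|H_{i,j}|_\infty)\le C_0\,r^{(i+j)M}\sum_{w\in W^{i+j}}|K(w)|_\infty=O(4^{-i-j}).
\]
So the entries of the row vector $H_j=\sum_iH_{i,j}$ are elements of $\mathcal E$ of norm $O(4^{-j})$. They do not depend on $f$. The same estimate gives $\|R_k\|_*=O(4^{-k})$. Substituting (6.4.1) into (7.2.2), we obtain
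\[
\mathcal Q^kf-\sum_{\zeta\in\Theta}\zeta^k\Big(\sum_{j\ge1}\zeta^{-j}H_j\Big)\mathbf u_\zeta\ \to\ 0\qquad\text{in }\mathcal E\otimes\C .
\]
Thus 7.1 Lemma applies, with $Y$ spanned by the real and imaginary parts of the entries of the vectors $\sum_j\zeta^{-j}H_j$, $\zeta\in\Theta$. Let $p$ be the integer it provides.

c) For every $k$ we have $\mu_{(n+k)M}(f)=\mu_{nM}(\mathcal Q^kf)$. Therefore
\[
\limsup_{n\to\infty}|\mu_{(n+p)M}(f)-\mu_{nM}(f)|\le\|\mathcal Q^{k+p}f-\mathcal Q^kf\|_* ,
\]
and the left side must be zero. By (6.4.1), $\sum_\zeta\zeta^n(\zeta^p-1)\alpha\mathbf u_\zeta\to0$. Hence $\alpha\mathbf u_\zeta=0$ unless $\zeta^p=1$. This proves (7.2.1) along the multiples of $M$, with $h'=pM$ and any $\theta\in(r,1)$ such that $\theta^M\ge1/\tau_0$. For the other $n$, apply this to the local functions $Q^if$ with $0<i<M$.
\end{proof}

\section{The limit space of an acylindrically hyperbolic group}

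We translate \S7 into a statement on subgraph counts. We then find a substitute for the conditions {\bf S} and {\bf I}, and prove the main theorem.

\subsection{Counting subgraphs of a ball}

For a non-empty finite set $F\subset\Gamma$, put $\nu_n(F)=r^n\#\{g\mid gF\subset\Gamma_n\}$. This is unchanged by left translation of $F$, so we may assume $1\in F$. Let $\chi_i(g)$ be the indicator of the condition $\max_{z\in F}\xi_g(z)\le i$. These functions are local, and equal to $1$ for large $i$. Sorting $g$ by its length gives $\nu_n(F)=\sum_{i=0}^nr^i\mu_{n-i}(\chi_i)$. Since $r<\theta$, (7.2.1) implies
\[
\nu_n(F)=\nu^{[n]}(F)+O(\theta^n),\qquad\text{where }\ \nu^{[n]}(F)=\sum_{i\ge0}r^i\mu^{[n-i]}(\chi_i). \tag{8.1.1}
\]

A color preserving isomorphism between connected subgraphs of the Cayley graph is determined by the image of one vertex, so it is a left translation. Thus, if $F$ is connected and belongs to the class $S$,
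\[
r^nA(S,\Gamma_n)=\nu_n(F)/\#\{g\mid gF=F\}. \tag{8.1.2}
\]
Classes $S$ which do not occur in the Cayley graph have $A(S,\Gamma_n)=0$. We conclude that there are $h'$-periodic sequences $\Lambda^{[n]}\in\prod_S\R\varphi(S)$ and $\lambda^{[n]}\ge1$ with
\[
r^n\M(\Gamma_n)=\Lambda^{[n]}+O(\theta^n),\qquad r^n\gamma_n=\lambda^{[n]}+O(\theta^n). \tag{8.1.3}
\]
Here $\lambda^{[n]}$ is the coefficient of $\Lambda^{[n]}$ at the one-vertex graph. Neither $h'$ nor $\theta$ depends on $S$.

\subsection{Shift invariance of linear relations}

In \cite[\S11.2]{Sa}, the conditions {\bf S} and {\bf I} serve to pass from the limit along $\Gamma_n$ to the limit along $\Gamma_{n-1}$. We pass to $\Gamma_{n+1}$ instead. Dead ends are then harmless, but disconnected sets have to be counted.

\begin{lemma}
Let $b_e\in\C$ for $e\in\Z/h'\Z$. If $\sum_eb_e\Lambda^{[e]}=0$, then $\sum_eb_e\Lambda^{[e+1]}=0$.
\end{lemma}

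\begin{proof}
Put $\psi(F)=\sum_eb_e\nu^{[e]}(F)$. By (8.1.2), $\psi$ vanishes on connected sets.

a) {\it $\psi(F)=0$ for every non-empty finite $F$.} Assume $1\in F$. In this step the parameter $m$ of 5.2 is variable again, and is so large that $F\subset B_\rho$. Put $B=B_{3\kappa M}$. Let $\nu_n'(F)$ be $r^n$ times the number of $g$ for which $F$ lies in a single connected component of $B\cap g^{-1}\Gamma_n$. Sort these $g$ by that component $F'$. Inclusion and exclusion, as in \cite[\S7.3]{Sa}, gives
\[
\nu_n'(F)=\sum_{F'}\ \sum_{F''\subset\partial F'}(-1)^{\#F''}\nu_n(F'\cup F'').
\]
Here $F'$ runs over the connected sets with $F\subset F'\subset B$, and $\partial F'$ is the set of neighbors of $F'$ in $B\setminus F'$. All the sets $F'\cup F''$ are connected. Hence
\[
|\psi(F)|\le\Big(\sum_e|b_e|\Big)\limsup_{n\to\infty}\big(\nu_n(F)-\nu_n'(F)\big). \tag{8.2.1}
\]

Let $gF\subset\Gamma_n$ and $\ell(g)\ge2M$. Write the normal word of $g$ as $uv$ with $|v|=M$, and suppose that the position $|u|$ is free. For $z\in F$, 5.2 Lemma shows that a geodesic from $1$ to $gz$ contains a vertex $ux$ with $x\in B_\rho$. Consider three paths: the path from $u$ to $g$ spelled by $v$, a geodesic from $u$ to $ux$, and the part of the first geodesic from $ux$ to $gz$. All three lie in $\Gamma_n$, the second because $\rho\le M$. Their total length is at most $2M+3\rho\le3M$, so they lie in $gB$. They connect $g$ to $gz$. Thus $g$ is counted in $\nu_n'(F)$.

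If the position $|u|$ is not free, some interval $[\,|u|-i,|u|+j\,]$ with $i,j\ge m$ is slow. By 4.3 Corollary, this happens for at most $C_1^3r^{-n'}\sum_{i,j\ge m}\exp(-\eta(i+j))$ elements of length $n'$. Sum over $n'\le n$; the finitely many elements with $\ell(g)<2M$ do not affect the limit. The upper limit in (8.2.1) is then at most a constant, independent of $m$, times $\exp(-2\eta m)$. Let $m\to\infty$.

b) We have $gz\in\Gamma_{n+1}$ if and only if $gza^{-1}\in\Gamma_n$ for some $a\in\Gamma_1$. So the indicator of $gF\subset\Gamma_{n+1}$ is
\[
\prod_{z\in F}\Big(1-\prod_{a\in\Gamma_1}\big(1-\mathbf 1_{\Gamma_n}(gza^{-1})\big)\Big).
\]
This is a polynomial in indicators with no constant term. Summing over $g$, we express $\nu_{n+1}(F)$ as a finite linear combination of numbers $\nu_n(F')$, $F'\ne\emptyset$, with coefficients independent of $n$. By a), $\sum_eb_e\nu^{[e+1]}(F)=0$ for all $F$. Now use (8.1.2).
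\end{proof}

\subsection{The residual representation of limit elements}

\begin{theorem}
Let $\Gamma$ be an acylindrically hyperbolic group, and let $G\not\ni1$ be any finite set generating $\Gamma$ as a monoid. Then $\Omega(\Gamma,G)$ is finite. Put $h=\#\Omega(\Gamma,G)$. There is $\theta\in(0,1)$ for which the following hold.

{\bf 1.} The pair $(\Gamma,G)$ is periodic with period $h$, and there are numbers $\lambda^{[e]}\ge1$, $e\in\Z/h\Z$, such that
\[
\#\Gamma_n=\big(\lambda^{[n]}+O(\theta^n)\big)r^{-n},\qquad\frac{\M(\Gamma_n)}{\#\Gamma_n}=\omega^{[n]}+O(\theta^n).
\]
The shift $\omega^{[e]}\mapsto\omega^{[e-1]}$ is a well-defined cyclic permutation of $\Omega(\Gamma,G)$. The map $\pi_\Omega:\omega^{[e]}\mapsto\sum_{j\ge0}a_j^{[e]}s^j$ is a well-defined surjection onto $\Omega(P)$, compatible with the shifts.

{\bf 2.} The series $P(t)$ and all coefficients of $P\M(t)$ extend meromorphically to the disc $|t|<r/\theta$. Their poles in this disc are simple and satisfy $t^h=r^h$.

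{\bf 3.} Every limit element is given by
\[
\omega^{[e]}\ =\ \frac{\sum_{x\in Z_h}x^{-e-1}\Res_{t=x}P\M(t)}{\sum_{x\in Z_h}x^{-e-1}\Res_{t=x}P(t)}\qquad(0\le e<h), \tag{8.3.1}
\]
and the denominator is not zero.

{\bf 4.} The non-zero residues $\Res_{t=x}P\M(t)$, $x\in Z_h$, form a basis of the complex linear span of $\Omega(\Gamma,G)$.
\end{theorem}

\begin{proof}
Let $\theta$ be as in (8.1.3). For the moment, let $h$ denote the minimal period of the sequence $\Lambda^{[n]}$.

1. By (8.1.3), the pair is periodic with period $h$, with $\omega^{[e]}=\Lambda^{[e]}/\lambda^{[e]}$ and $a_1^{[e]}=r\lambda^{[e-1]}/\lambda^{[e]}$, and the two estimates hold. So $\Omega(\Gamma,G)$ consists of the $\omega^{[e]}$. It remains to see that these $h$ elements are distinct.

Suppose $\omega^{[e]}=\omega^{[e']}$. Then $\Lambda^{[e]}=b\Lambda^{[e']}$ for some $b>0$. By 8.2 Lemma, $\Lambda^{[e+j]}=b\Lambda^{[e'+j]}$ for all $j\ge0$. Summing the one-vertex coefficients over a period gives $b=1$. Thus $h$ divides $e-e'$. Hence $h=\#\Omega(\Gamma,G)$, and the statements on the shift and on $\pi_\Omega$ follow.

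2. By (8.1.3), the difference
\[
P\M(t)-\frac{\sum_{e=0}^{h-1}\Lambda^{[e]}(t/r)^e}{1-(t/r)^h}
\]
is holomorphic for $|t|<r/\theta$. The series $P(t)$ is one of the coefficients of $P\M(t)$.

3. For $x\in Z_h$, part 2 gives
\[
\Res_{t=x}P\M(t)=-\frac xh\sum_{e=0}^{h-1}(x/r)^e\Lambda^{[e]}. \tag{8.3.2}
\]
By Fourier inversion, the numerator of (8.3.1) is $-r^{-e}\Lambda^{[e]}$ and the denominator is $-r^{-e}\lambda^{[e]}$.

4. The map $(b_e)\mapsto\sum_eb_e\Lambda^{[e]}$ sends $\C^{\Z/h\Z}$ onto the span of $\Omega(\Gamma,G)$. By 8.2 Lemma its kernel is shift invariant, so the kernel is spanned by the characters it contains. The images of the other characters therefore form a basis. By (8.3.2), they are the non-zero residues up to non-zero factors.
\end{proof}

The following example shows that the poles of $P(t)$, which are the only ones on the right side of the trace formula, do not suffice to recover the single limit elements.

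\begin{example}
Let $H=\Z/2\Z*\Z/5\Z$ and $\Gamma=H\times\Z/3\Z$. Let $G$ consist of the non-trivial elements of the three cyclic groups. The group $\Gamma$ is non-elementary hyperbolic. Counting alternating words gives
\[
\sum_n\#H_n\,t^n=\frac{(1+t)(1+4t)}{(1-t)(1-4t^2)},\qquad
P(t)=(1+2t)\sum_n\#H_n\,t^n=\frac{(1+t)(1+4t)}{(1-t)(1-2t)} .
\]
So $r=\frac12$ and $\gamma_n\sim9\cdot2^n$. The space $\Omega(P)$ is a point, and the only trace is the sum of all limit elements.

Let $S$ be the class of the triangle $\{1\}\times\Z/3\Z$. Then $A(S,\Gamma_n)=\#H_{n-1}$, and $\#H_n=\frac92\,2^n-\frac16(-2)^n-\frac{10}3$. Thus $A(S,\Gamma_n)/\gamma_n$ tends to $\frac7{27}$ along even $n$ and to $\frac{13}{54}$ along odd $n$. In (8.3.1) the two values are separated by the residue of $P\M(t)$ at $t=-\frac12$, where $P(t)$ is holomorphic.
\end{example}

\section{Concluding remarks and problems}

{\bf 1.} Ding and Yang \cite{DY2} prove that, for an acylindrically hyperbolic group and $G=G^{-1}$, the number of conjugacy classes meeting $\Gamma_n$ is comparable to $\#\Gamma_n/n$. They deduce that the conjugacy growth series is transcendental whenever the growth is purely exponential. Theorem 2 supplies this hypothesis. Combined with their preprint, it therefore gives the transcendence conjectured by Antol\'{\i}n and Ciobanu \cite{AC}. None of our proofs depends on \cite{DY2}.

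\medskip\noindent
{\bf 2.} The proof of Theorem 3 does not identify the period $h$. The example above shows that it can exceed $\#\Omega(P)$.

\smallskip
{\bf Problem 1.} Describe $h$ in terms of $(\Gamma,G)$. Is $h=1$ for mapping class groups with the usual Dehn twist generators?

\medskip\noindent
{\bf 3.} Artin groups of finite type have infinite center, so they are not acylindrically hyperbolic. Theorem 3 does not apply to them, and we do not settle \cite[\S12 Problem 5.1]{Sa}.

\smallskip
{\bf Problem 2.} Is $\Omega(\Gamma,G)$ finite when $\Gamma$ is a central extension by $\Z$ of an acylindrically hyperbolic group?

\medskip\noindent
{\bf 4.} Theorem 1 holds for monoids, whereas Theorem 3 is proved only for groups. The finiteness of the state set $\Xi$ rests on the bound $|\ell(gz)-\ell(g)|\le\|z\|$, which uses inverses.

\smallskip
{\bf Problem 3.} Extend Theorem 3 to finitely generated submonoids of acylindrically hyperbolic groups which contain independent loxodromic elements.

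\end{document}
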